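# Near-optimality of the Johnson configuration for every distance ratio

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M(d)$ be the largest size of a two-distance set in $\mathbb R^d$. Bu, Lee, Sheng, Tsai, Yi and Yu proved that the Johnson configuration, with $\binom{d+1}2$ points, is optimal for the distance ratio $1:\sqrt2$. We treat all ratios at once. We show that $M(d)\le\binom{d+1}2+O(1)$ unless one of $d,\dots,d+3$ is an odd square, and that $M(d)\le\binom{d+1}2+5$ for a set of dimensions of density one. We also prove that Blokhuis's bound $\binom{d+2}2$ is attained only for $d=1$ and $d=8$.

## 1. Introduction

Put $F(d)=d(d+1)/2$. The Johnson configuration $\{e_i+e_j:1\le i<j\le d+1\}$ and the theorem of Blokhuis [4] and Bannai–Bannai–Stanton [2] give
$$F(d)\le M(d)\le F(d+1)=F(d)+d+1 .$$
By Larman, Rogers and Seidel [9], a two-distance set in $\mathbb R^d$ with more than $2d+3$ points has distance ratio $\sqrt{\kappa-1}:\sqrt\kappa$ for an integer $\kappa\ge2$.

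### Previous results

- Lisoněk [10] completed the list $M(1),\dots,M(8)=3,5,6,10,16,27,29,45$.
- Bu, Lee, Sheng, Tsai, Yi and Yu [5] proved the bound $F(d)$ for $\kappa=2$ and $d\ge9$, with uniqueness for $d\ge10$. They deduced $M(d)=F(d)$ for $9\le d\le21$ and $M(22)=275$. Their root-lattice method is specific to $\kappa=2$.
- Ge, Koolen and Munemasa [7] proved $M(23)\ge277$, and Yi [12] proved $M(23)\le299$.
- For *spherical* sets, Glazyrin and Yu [8], following Musin [11], proved the bound $F(d)$ for $d\ge7$ unless $d+3$ is an odd square.

For general sets in dimensions $d\ge24$, the best previous bound known to me is $F(d)+d+1$. Whether it is attained in any dimension other than $1$ and $8$ is recorded as open in [12]. Bannai, Bannai, Lee, Xiang and Yu [3] excluded examples with a particular coherent-configuration structure.

### New results

**Theorem 1.** There are absolute constants $C$ and $T$ with the following property. Let $\kappa\ge2$ be an integer and let $X\subset\mathbb R^d$ be a two-distance set with ratio $\sqrt{\kappa-1}:\sqrt\kappa$.

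(a) If $d>(2\kappa-1)^2$, then $|X|\le F(d)+C$.

(b) If $d>(2\kappa-1)^2+T$, then $|X|\le F(d)+5$.

The constants do not depend on $\kappa$, so the hypothesis on the ratio can be removed.

**Corollary 2.** Let $d\ge9$.

(a) If none of $d,d+1,d+2,d+3$ is an odd square, then $M(d)\le F(d)+C$.

(b) If $[d-T,d+3]$ contains no odd square, then
$$\binom{d+1}2\le M(d)\le\binom{d+1}2+5 .$$
This covers all but $O(\sqrt x)$ of the dimensions $d\le x$.

The next result also covers the exceptional dimensions.

**Theorem 3.** $M(d)=\binom{d+2}2$ if and only if $d\in\{1,8\}$.

In the dimensions of Corollary 2, Yi [12] showed that the largest isosceles set has $\max\{M(d),F(d)+1\}$ points. Hence Erdős's isosceles-set problem is also determined there up to an additive constant.

I have not computed $C$ and $T$, and I do not know whether the additive $5$ can be removed. For $\kappa=2$ it can, by [5].

### Method

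We encode $X$ by a matrix $B$ with constant diagonal and off-diagonal entries $\pm1$, as in [5, 6]. When $|X|>F(d)$, the linear map behind Blokhuis's bound is an isometry onto a subspace of small codimension. This forces the covariance of $X$ to be nearly scalar (§3). Consequently $B$ has a large negative eigenvalue and, if $X$ is not spherical, a small positive one (§4). After these two directions are deleted, the tensor squares of the points satisfy only boundedly many linear relations (§5).

The use of Frobenius projections is inspired by Balla's work on equiangular lines [1]. Theorem 3 is proved algebraically in §6, using only §2.

## 2. Setup

Throughout, $d\ge9$ and $X=\{x_1,\dots,x_N\}\subset\mathbb R^d$ is a two-distance set with $N>F(d)$. By Blokhuis's bound, $X$ affinely spans $\mathbb R^d$ and $N\le F(d+1)$. Put
$$\gamma=2\kappa-1\ge3,\qquad L=\gamma^2-1,\qquad \tau=d+4-\gamma^2 .$$
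Scale $X$ so that its squared distances are $2(\gamma\pm1)$, and put its centroid at $0$. Then $|x_i|^2\le2(\gamma+1)\le3\gamma$.

Products of vectors in $\mathbb R^N$ are taken entrywise, and $\|\cdot\|$ is the Frobenius norm. Let $f_1,\dots,f_d\in\mathbb R^N$ be the coordinate functions on $X$. They are orthogonal to the all-ones vector $\mathbf 1$. Choose the axes so that they are mutually orthogonal, with $\eta_a=|f_a|^2$ and $\eta_1\ge\dots\ge\eta_d>0$. Let $\Pi$ be the orthogonal projection onto $\mathcal A=\operatorname{span}(\mathbf 1,f_1,\dots,f_d)$.

Put $q_i=(|x_i|^2-\gamma)/2$ and write
$$q=\bar q\,\mathbf 1+\ell+u,\qquad \ell=\sum_at_af_a,\qquad u\perp\mathcal A,\qquad \rho=2\bar q+|t|^2 .$$
The set $X$ is spherical exactly when $u=0$.

The matrix $B_{ij}=\gamma-\frac12|x_i-x_j|^2$ satisfies
$$B=\sum_af_af_a^{\mathsf T}-q\mathbf 1^{\mathsf T}-\mathbf 1q^{\mathsf T},\qquad (B_{ij}^2)=LI+\mathbf 1\mathbf 1^{\mathsf T}.\tag{1}$$
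It has at most $d+1$ positive eigenvalues, so $(N\gamma)^2\le(d+1)\operatorname{tr}B^2=(d+1)N(N+L)$. This is the relative bound of [5]. If $\gamma^2\ge d+4$, it gives $N\le(d+1)(d+3)/3\le F(d)$. Therefore
$$\tau\ge1.\tag{2}$$
Thus $(2\kappa-1)^2\le d+3$, and Corollary 2 follows from Theorem 1.

For $z\in\mathbb R^N$ put $S(z)=\sum_iz_ix_ix_i^{\mathsf T}$. Expanding $\sum_{i,j}z_iz_jB_{ij}^2$ by (1) gives
$$L|z|^2=\|S(z)\|^2-4\sum_a\langle z,f_a\rangle\langle z,qf_a\rangle+2\langle z,q\rangle^2\qquad(z\perp\mathbf 1).\tag{3}$$
In particular,
$$L|z|^2=\|S(z)\|^2+2\langle z,q\rangle^2\qquad(z\perp\mathcal A).\tag{4}$$
Taking $z=u$ gives
$$|u|^2\le L/2.\tag{5}$$

### Reduction to sequences

The hypothesis of Theorem 1(a) says that $\tau\ge5$. If (a) fails, there is a sequence of sets with $\tau\ge5$ and $N-F(d)\to\infty$. If (b) fails, there is a sequence with $\tau\to\infty$ and $N\ge F(d)+6$. In both cases $d\to\infty$. It therefore suffices to prove the following for every sequence with $d\to\infty$.

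- **Regime I.** If $\tau\to\infty$, then $N\le F(d)+5$ along a subsequence.
- **Regime II.** If $\tau\ge5$ is constant, then $N-F(d)$ is bounded along a subsequence.

In §§3–5 we fix such a sequence and pass to subsequences freely. Implied constants may depend on the sequence, but not on indices such as $a$ or $i$. We write $A\gtrsim A'$ for $A'=O(A)$. Put
$$\delta=\sqrt{\tau/d},\qquad \lambda=\frac{L(d+1)}{2\gamma}.$$
From $\gamma^2+\tau=d+4$ and $N=d^2/2+O(d)$ we get
$$1/\gamma\le\delta\le1,\qquad \lambda\asymp\gamma d,\qquad \frac{\lambda}{\delta N}\asymp\frac{\gamma}{\delta d}=O(\tau^{-1/2}).\tag{6}$$
If $\delta\to0$, then $\gamma^2\sim d$ and $N\sim\gamma\lambda$.

## 3. The covariance is nearly scalar

Let $\nu=(|\ell|^2+|u|^2)/N$, and let $\bar\eta=N(\gamma+2\bar q)/d$ be the mean of the $\eta_a$. By (1),
$$N(N+L)=\operatorname{tr}B^2=\sum_a\eta_a^2+N^2(4\bar q^2+2\nu).$$
Equivalently,
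$$\frac1{N^2}\sum_a(\eta_a-\bar\eta)^2+4\Bigl(1+\frac1d\Bigr)\bar q^2+\frac{4\gamma\bar q}d+2\nu=\frac{\tau-4}d+\frac LN.\tag{7}$$
The right side is at most $\delta^2$, and $\gamma/d=O(\delta)$. Hence
$$\bar q=O(\delta),\qquad \nu=O(\delta^2),\qquad |q|=O(\delta\sqrt N).$$

Each row of $B$ has squared length $N+L$, and $Bf_a=\eta_af_a-\langle q,f_a\rangle\mathbf 1$. By Cauchy–Schwarz,
$$\max_if_a(i)^2=O(N/\eta_a).\tag{8}$$
Thus $|f_a^2|^2=O(N)$ and $\langle q,f_a^2\rangle=O(\delta N)$.

Put $m_{abc}=\langle f_af_b,f_c\rangle$ and $k_c=\eta_c^{-1}\sum_{a,b}m_{abc}^2$. Taking $z=f_c$ in (3) gives $k_c\le L+4\langle q,f_c^2\rangle$. Therefore
$$k_c=O(\delta N),\qquad 0\le\sum_ck_c\le Ld+4\gamma N\bar q+8|q|^2=O(\gamma\delta N).\tag{9}$$

**Lemma 4.** Define $\varepsilon_a$ by $\sum_b|(I-\Pi)(f_af_b)|^2=\gamma\lambda-\varepsilon_a$.

(i) We have $\varepsilon_a\ge0$ and $\sum_a\varepsilon_a\le L(d+2)$. For every index set $J$, we have $\sum_{a\in J}\varepsilon_a\le\frac L2(d+2+|J|^2)$.

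(ii) At most four indices satisfy $\eta_a<\lambda/6$.

(iii) $\sum_a|\eta_a-\lambda|=O(\delta N)$.

(iv) If $\delta\to0$, then $\eta_a=\lambda-\varepsilon_a/\gamma+o(\lambda)$ uniformly in $a$.

*Proof.* (i) Let $R$ be the adjoint of the map $S$ from $\mathcal A^\perp$ to the symmetric $d\times d$ matrices. For $E_{ab}=(e_ae_b^{\mathsf T}+e_be_a^{\mathsf T})/2$ we have $RE_{ab}=(I-\Pi)(f_af_b)$.

By (4), all singular values of $R$ are at most $\sqrt L$, and at least $N-d-2$ of them equal $\sqrt L$. So $\mathcal K=L\,\mathrm{Id}-R^*R$ satisfies $0\preceq\mathcal K\preceq L\,\mathrm{Id}$ and has rank at most $d+2$.

The numbers $\varepsilon_{ab}=\langle\mathcal KE_{ab},E_{ab}\rangle$ are symmetric in $a,b$, lie in $[0,L]$, and sum to $\operatorname{tr}\mathcal K\le L(d+2)$. Since $L\sum_b\|E_{ab}\|^2=\gamma\lambda$, we have $\varepsilon_a=\sum_b\varepsilon_{ab}$. Finally,
$$2\sum_{a\in J}\varepsilon_a\le\operatorname{tr}\mathcal K+\sum_{a,b\in J}\varepsilon_{ab}.$$

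(ii) We have $3\gamma\eta_a\ge\sum_b|f_af_b|^2\ge\gamma\lambda-\varepsilon_a$. So $\eta_a<\lambda/6$ forces $\varepsilon_a>L(d+1)/4$. Now apply (i).

(iii) Decompose $f_af_b$ along $\mathbf 1$, the $f_c$ and $\mathcal A^\perp$. Summing the squared lengths over $b$ gives
$$\gamma\eta_a+2\langle q,f_a^2\rangle=\frac{\eta_a^2}N+\sum_{b,c}\frac{m_{abc}^2}{\eta_c}+\gamma\lambda-\varepsilon_a.\tag{10}$$
Since $\sum_a\eta_a^2\le N(N+L)$, it follows that
$$\gamma\sum_a|\eta_a-\lambda|\le6\gamma\sum_i|q_i|+(N+L)+\sum_ck_c+L(d+2)=O(\gamma\delta N).$$

(iv) Separate the at most four indices $c$ from (ii). By (9), the double sum in (10) is at most
$$6\eta_ak_a/\lambda+O(\delta N)=O\bigl(\delta\gamma(\eta_a+\lambda)\bigr).$$
Also $\eta_a^2/N=O(\eta_a)$, $\langle q,f_a^2\rangle=o(\gamma\lambda)$, and $\gamma\to\infty$. So (10) gives $\eta_a=\lambda-\varepsilon_a/\gamma+o(\eta_a+\lambda)$. This implies $\eta_a=O(\lambda)$, and the claim follows. ∎

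When $\delta$ does not tend to $0$, we control $\eta_1$ differently. A large $\eta_1$ would split $X$ into two parts lying near complementary subspaces, and such a set has too few points.

**Lemma 5.** $\eta_1=o(N)$.

*Proof.* Suppose that $\eta_1\gtrsim N$ along a subsequence, and put $f=f_1$. By (8), $f$ is bounded. It has mean zero and $|f|^2\gtrsim N$. So there is a constant $c>0$ such that each of the sets $\{f\ge c\}$ and $\{f\le-c\}$ has at least $cN$ elements.

Use the orthonormal basis $\mathbf 1/\sqrt N$, $f_b/\sqrt{\eta_b}$ of $\mathcal A$. Lemma 4(i),(ii) gives
$$\frac12\sum_{i,j}\Pi_{ij}^2(f(i)-f(j))^2=\sum_b\frac{|(I-\Pi)(ff_b)|^2}{\eta_b}\le6\gamma+4\max_if(i)^2=O(\gamma).$$
Since $\sum_{i,j}\Pi_{ij}^2=d+1$, Cauchy–Schwarz gives $\sum_{i,j}\Pi_{ij}^2|f(i)-f(j)|=o(d)$. Averaging over $s\in(-c,c)$, we find a set $Y=\{i:f(i)>s\}$ with
$$cN\le|Y|\le(1-c)N,\qquad \sum_{i\in Y,\,j\notin Y}\Pi_{ij}^2=o(d).$$

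Let $D_Y$ be the coordinate projection onto $Y$. Let $\sigma_0,\dots,\sigma_d\in[0,1]$ be the eigenvalues of $\Pi D_Y\Pi$ on $\mathcal A$. The last sum equals $\sum_k\sigma_k(1-\sigma_k)$. Let $d_1$ be the number of $\sigma_k>1/2$, and put $d_2=d+1-d_1$. Truncating singular values shows that $D_Y\Pi$ is within squared Frobenius distance $o(d)$ of a matrix of rank $d_1$. The same holds for $(I-D_Y)\Pi$, with rank $d_2$.

Let $\Lambda\to\infty$ sufficiently slowly. Since $\sum_a\eta_a=O(\lambda d)$, only $o(d)$ columns of $\mathsf X=[f_1\cdots f_d]$ have $\eta_a>\Lambda\lambda$. The remaining columns form a matrix of squared operator norm at most $\Lambda\lambda$. Hence $D_Y\mathsf X=D_Y\Pi\mathsf X$ is within squared distance $o(\lambda d)=o(\gamma N)$ of a matrix of rank at most $d_1+o(d)$. That is, there is an orthogonal projection $P$ of $\mathbb R^d$ with
$$\operatorname{rank}P\le d_1+o(d),\qquad \sum_{i\in Y}|x_i-Px_i|^2=o(\gamma N).$$

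Consider the vectors $z$ that are supported on $Y$, are orthogonal to $\mathcal A$ and $q$, and satisfy $PS(z)P=0$. They form a space of dimension $r\ge|Y|-(d+2)-F(\operatorname{rank}P)$. By (4), each of them satisfies
$$L|z|^2=\Bigl\|\sum_{i\in Y}z_i\bigl(x_ix_i^{\mathsf T}-Px_ix_i^{\mathsf T}P\bigr)\Bigr\|^2.$$
Sum this over an orthonormal basis and use Bessel's inequality:
$$Lr\le\sum_{i\in Y}\bigl(|x_i|^4-|Px_i|^4\bigr)\le6\gamma\sum_{i\in Y}|x_i-Px_i|^2=o(\gamma^2N).$$
Thus $|Y|\le d_1^2/2+o(N)$. In the same way, $N-|Y|\le d_2^2/2+o(N)$. Hence $\sqrt{|Y|}+\sqrt{N-|Y|}\le(1+o(1))\sqrt N$. This contradicts $cN\le|Y|\le(1-c)N$. ∎

## 4. Two eigenvalues of $B$

We may assume that the sets in the sequence are all spherical or all non-spherical.

Suppose $X$ is non-spherical. Then $\mathbf 1,f_1,\dots,f_d,q$ are linearly independent and span the column space of $B$. By (1), the nonzero eigenvalues of $B$ are
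$$\lambda_1\ge\dots\ge\lambda_{d+1}=:W>0>-\mu.$$
Compressing $B$ to $\mathbf 1^\perp$ gives the interlacing inequalities $\lambda_a\ge\eta_a\ge\lambda_{a+1}$.

Choose $z$ with $\langle z,\mathbf 1\rangle=-1$, $\langle z,f_a\rangle=-t_a$ and $\langle z,q\rangle=\bar q$. Then $Bz=u$ and $z^{\mathsf T}Bz=\rho$. Since $B^2\succeq WB$, (5) gives
$$\rho W\le|u|^2\le L/2.\tag{11}$$
For real $s$, the vector $z=\mathbf 1/\sqrt N+s(\ell+u)/|\ell+u|$ gives
$$(1+s^2)\mu\ge-z^{\mathsf T}Bz\ge2N\bar q+2sN\sqrt\nu-s^2\eta_1.\tag{12}$$

**Lemma 6.** The following hold along a subsequence. If $X$ is spherical, then $\rho>0$. If $X$ is non-spherical, then $\mu\gtrsim\delta N$ and $\delta W=O(L)$, and moreover:

- in Regime I, both $\delta W$ and $\delta^2NW/\mu$ are at most $(\frac12+o(1))L$;
- in Regime II, $\lim W/\lambda<1$.

*Proof in Regime I.* By (6), $\lambda=o(\delta N)$. Also $\eta_1=o(\delta N)$. This follows from Lemma 4(iv) if $\delta\to0$, and from Lemma 5 if $\delta\gtrsim1$. Lemma 4(iii) now gives
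$$\sum_a(\eta_a-\bar\eta)^2\le\sum_a(\eta_a-\lambda)^2=o(\delta^2N^2).$$
So (7) becomes $4\bar q^2+2\nu=(1+o(1))\delta^2$. There are two cases.

Suppose $\nu=o(\delta^2)$. Then $2|\bar q|\sim\delta$. By (9),
$$0\le Ld/N+4\bar q(\gamma+2\bar q)+8\nu.$$
Here $\gamma+2\bar q\ge\gamma/2$ eventually, and $Ld/N+8\nu=o(\gamma\delta)$. Therefore $2\bar q\sim\delta$, and $\rho\ge(1-o(1))\delta$. In the non-spherical case, (12) with $s=0$ gives $\mu\ge(1-o(1))\delta N$, and (11) gives the remaining claims.

Suppose instead that $\nu\gtrsim\delta^2$. By (5), $N\nu\le\eta_1|t|^2+L/2$. Since $L=o(\delta^2N)$ and $\eta_1=o(\delta N)$, we get $|t|^2/\delta\to\infty$. Hence $\rho/\delta\to\infty$. In the non-spherical case, (11) gives $\delta W=o(L)$, and (12) with a large constant $s$ gives $\mu\gtrsim\delta N$. The claims follow.

*Proof in Regime II.* Here $\delta\to0$, $\gamma^2\sim d$ and $\lambda\sim N/\gamma\asymp\delta N$. Lemma 4(iv) gives $\eta_1\le(1+o(1))\lambda$. By (7) we may assume that the following finite limits exist:
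$$c=\lim(1+2\gamma\bar q),\quad \alpha=\lim\frac{\gamma^2|u|^2}N,\quad \alpha'=\lim\frac{\gamma^2|\ell|^2}N,\quad \Delta=\lim\frac{\sum_a(\eta_a-\bar\eta)^2}{\lambda^2}.$$
By (9), $c\ge0$. By (5), $\alpha\le1$. Multiplying (7) by $\gamma^2$ gives
$$\Delta+c^2+2(\alpha+\alpha')=\tau-1\ge4.\tag{13}$$

We claim that $\Delta\le1$. Let $J$ consist of the $\lfloor d^{1/4}\rfloor$ indices with the largest $\varepsilon_a$. By Lemma 4(i), $\varepsilon_a=o(\gamma\lambda)$ for $a\notin J$, and $\sum_{a\in J}\varepsilon_a\le(1+o(1))\gamma\lambda$. By Lemma 4(iii),(iv),
$$\sum_a(\eta_a-\lambda)^2\le\sum_{a\in J}|\eta_a-\lambda|\frac{\varepsilon_a}\gamma+o(\lambda)\sum_a|\eta_a-\lambda|\le(1+o(1))\lambda^2.$$
This proves the claim.

It follows that
$$c-1+\alpha+\alpha'>0.\tag{14}$$
This is clear if $c>1$. If $0\le c\le1$, then by (13) the left side is at least $c-1+(3-c^2)/2\ge1/2$.

If $X$ is spherical, then $\alpha=0$. Since $|t|^2\ge|\ell|^2/\eta_1$, we get $\liminf\gamma\rho\ge c-1+\alpha'>0$.

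Now let $X$ be non-spherical. Taking $s=\sqrt{\alpha+\alpha'}$ in (12) and using (14) gives $\mu\gtrsim\lambda\asymp\delta N$. Also $W\le\eta_d\le(1+o(1))\lambda$, so $\delta W=O(L)$.

We may assume that $W/\lambda$ converges. Suppose its limit is $1$. Then $\eta_a\sim\lambda$ uniformly, so $\Delta=0$ by Lemma 4(iii). On the column space of $B$, the form $(B-WI)/\lambda$ has exactly one negative eigenvalue. Its Gram matrix on the vectors $\mathbf 1/\sqrt N$, $u/|u|$, $\gamma\ell/\sqrt N$ tends to
$$\begin{pmatrix}-c&-\sqrt\alpha&-\alpha'\\-\sqrt\alpha&-1&0\\-\alpha'&0&0\end{pmatrix}.$$
This limit has at most one negative eigenvalue. So the Schur complement $\begin{pmatrix}\alpha-c&-\alpha'\\-\alpha'&0\end{pmatrix}$ of its middle entry is positive semidefinite. Thus $\alpha'=0$ and $0\le c\le\alpha\le1$. The left side of (13) is then at most $3$, a contradiction. ∎

## 5. Proof of Theorem 1

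### The spherical case

Put $y_i=x_i-t$, so that $B_{ij}=\langle y_i,y_j\rangle-\rho$. By Lemma 6, $\rho>0$, which is the situation treated by Musin [11]. For $z\perp\mathbf 1$,
$$L|z|^2=\Bigl\|\sum_iz_iy_iy_i^{\mathsf T}\Bigr\|^2-2\rho\Bigl|\sum_iz_iy_i\Bigr|^2.$$
So $z\mapsto\sum_iz_iy_iy_i^{\mathsf T}$ is injective on $\mathbf 1^\perp$, and $N\le F(d)+1$.

### The non-spherical case

Write
$$B=\sum_{j=1}^{d+1}p_jp_j^{\mathsf T}-\varphi\varphi^{\mathsf T},$$
where the vectors are mutually orthogonal, $|p_j|^2=\lambda_j$ and $|\varphi|^2=\mu$. Put $\psi=p_{d+1}$ and $\omega=\psi^2$. The diagonals of $B$ and $B^2$ give
$$\sum_jp_j^2-\varphi^2=\gamma\mathbf 1,\qquad \sum_j\lambda_jp_j^2+\mu\varphi^2=(N+L)\mathbf 1.\tag{15}$$

**Step 1: the space of relations.** Let $Z$ be the orthogonal complement of $\mathbf 1$ and all products $p_jp_k$ with $j,k\le d$. With $r=\dim Z$,
$$N\le F(d)+1+r.\tag{16}$$
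For $z\in Z$, (15) gives $\langle z,\omega\rangle=\langle z,\varphi^2\rangle$ and $W\langle z,\omega\rangle+\mu\langle z,\varphi^2\rangle=0$. Hence $z$ is orthogonal to both $\omega$ and $\varphi^2$.

Let $K$ be the matrix with columns $\psi p_1,\dots,\psi p_{d+1}$. Put
$$\xi=\psi\varphi,\qquad b=|\xi|^2,\qquad A=\operatorname{diag}(\psi)\,B\operatorname{diag}(\psi)=KK^{\mathsf T}-\xi\xi^{\mathsf T}.$$
For $z\in Z$, expanding $B_{ij}^2$ gives
$$L|z|^2=\sum_{i,j}z_iz_jB_{ij}^2=2\sum_{j\le d}\langle z,\psi p_j\rangle^2-2\langle z,\xi\rangle^2=2z^{\mathsf T}Az.\tag{17}$$
Since $\omega$ is the last column of $K$, we also have
$$\omega^{\mathsf T}A\omega/|\omega|^2\ge|\omega|^2-b.\tag{18}$$

**Step 2: a bound for $r$.** By (1), $\operatorname{tr}A=\gamma W$ and $\operatorname{tr}A^2=L|\omega|^2+W^2$. Let $P$ be the orthogonal projection onto a $(d+2)$-dimensional space containing the range of $A$. Put
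$$\theta=\frac{\gamma W}{d+2},\qquad H=\|A-\theta P\|.$$
Then
$$H^2=L|\omega|^2+\Bigl(1-\frac{\gamma^2}{d+2}\Bigr)W^2\le L|\omega|^2+\delta^2W^2.\tag{19}$$
By Lemma 6 and (6), $\theta=O(L/\sqrt\tau)$. Also $\theta\le(W/\lambda)L/2$. So $\theta=o(L)$ in Regime I, and $L/2-\theta\gtrsim L$ in both regimes.

Evaluate $A-\theta P$ on an orthonormal basis of $Z$ together with $\omega/|\omega|$. By (17) and (18),
$$r(L/2-\theta)^2+(|\omega|^2-b-\theta)_+^2\le H^2.\tag{20}$$
For all real $y,s$ we have $Ly-(y-s)_+^2\le Ls+L^2/4$. Combining (19) and (20) therefore gives
$$r(L/2-\theta)^2\le L^2/4+L(b+\theta)+\delta^2W^2.\tag{21}$$

**Step 3: a bound for $b$.** By (15),
$$(\mu+\lambda)\varphi^2=(N+L-\gamma\lambda)\mathbf 1+\sum_j(\lambda-\lambda_j)p_j^2.$$
Let $Q$ be the diagonal matrix with entries $(\lambda-\lambda_j)_+$. Taking the inner product with $\omega$ gives
$$(\mu+\lambda)b\le(N+L-\gamma\lambda)W+\operatorname{tr}(QK^{\mathsf T}K).$$

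By interlacing and Lemma 4(iii), $D:=\operatorname{tr}Q\le\lambda+\sum_a|\eta_a-\lambda|=O(\delta N)$. Also $\|Q\|\le\sqrt{\lambda D}$. By polar decomposition, $K^{\mathsf T}K=U^{\mathsf T}KK^{\mathsf T}U$ for some $U$ with $U^{\mathsf T}U=I$. Since $KK^{\mathsf T}=\theta P+(A-\theta P)+\xi\xi^{\mathsf T}$,
$$\operatorname{tr}(QK^{\mathsf T}K)\le\theta D+\sqrt{\lambda D}\,H+\lambda b.$$
Moreover,
$$N+L-\gamma\lambda=\tau d/2+O(d)=(1+O(1/\tau))\delta^2N.$$
Cancel $\lambda b$, divide by $\mu\gtrsim\delta N$, and use (6):
$$b\le(1+O(1/\tau))\frac{\delta^2NW}\mu+O(\theta)+O(\tau^{-1/4}H).\tag{22}$$

**Step 4: conclusion.** By Lemma 6 and (22), $b=O(L+H)$. By (20), $|\omega|^2\le H+b+\theta=O(L+H)$. Then (19) gives $H^2=O(L^2+LH)$. Hence $H=O(L)$ and $b=O(L)$.

In Regime II, (21) now gives $r=O(1)$, so $N-F(d)$ is bounded by (16).

In Regime I, Lemma 6 and (22) give $b\le(\frac12+o(1))L$. So (21) becomes
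$$(1-o(1))\frac r4\le\frac14+\frac12+\frac14+o(1).$$
Since $r$ is an integer, eventually $r\le4$. By (16), $N\le F(d)+5$. This proves Theorem 1. ∎

## 6. Proof of Theorem 3

The cases $d\le8$ follow from the values listed in §1. Suppose that $d\ge9$ and $N=\binom m2$, where $m=d+2$.

The set $X$ is not spherical. Otherwise $\operatorname{tr}S(z)=2\langle z,q\rangle=0$ on $\mathcal A^\perp$. Then (4) would embed $\mathcal A^\perp$, which has dimension $F(d)$, in the traceless symmetric matrices, and this is impossible.

### A quartic form

Give $V=\mathbb R^d\times\mathbb R^2$ the nondegenerate form
$$g\bigl((x,a,b),(x',a',b')\bigr)=\langle x,x'\rangle-ab'-ba'.$$
Put $v_i=(x_i,q_i,1)$ and $w=(0,-1,0)$. The $v_i$ span $V$, and
$$g(v_i,v_j)=B_{ij},\qquad g(w,v_i)=1,\qquad g(w,w)=0.$$
By (1), the tensors $v_i\otimes v_i$ have a nonsingular Gram matrix, so they are linearly independent.

In this section $y^k$ denotes the symmetric $k$-linear form $g(y,\cdot)^{\otimes k}$. Put $h=\sum_iv_i^2$, and define a symmetric $4$-linear form by
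$$\Psi(a,b,c,e)=\sum_iv_i^4(a,b,c,e)-\frac L2\bigl[g(a,b)g(c,e)+g(a,c)g(b,e)+g(a,e)g(b,c)\bigr].$$
View $\Psi$ as a map from $\operatorname{Sym}^2V$ to symmetric bilinear forms. Let $g^{-1}\in\operatorname{Sym}^2V$ be the inverse of $g$. Direct substitution gives
$$\Psi(v_i\otimes v_i)=h-\tfrac{\gamma L}2g,\qquad \Psi(g^{-1})=\gamma h-\tfrac{(d+4)L}2g,\tag{23}$$
and
$$\Psi(y\otimes y)=h-\tfrac L2g(y,y)\,g-Ly^2\quad\text{whenever all }g(y,v_i)=\pm1.\tag{24}$$

Put $c_0=L\tau/(d+4)$, which is nonzero by (2), and let $\Phi=\Psi-c_0w^4$. By (23) and (24), the kernel of $\Phi$ contains all the differences $v_i\otimes v_i-v_1\otimes v_1$, and also
$$(d+4)\,v_1\otimes v_1-\gamma g^{-1}-\tau\,w\otimes w.$$
The functional $w^2$ vanishes on the differences but not on this last tensor. Hence $\Phi$ has rank at most $\binom{m+1}2-N=m$.

The form $\beta=\Phi(w\otimes w)=h-Lw^2$ is nondegenerate. Indeed, for $y=(x,a,b)$ the function $i\mapsto g(y,v_i)$ equals $f-bu$ with $f\in\mathcal A$. The map $y\mapsto(f,b)$ is a linear isomorphism, and
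$$\beta(y,y)=|f|^2+(|u|^2-L)b^2,$$
where $|u|^2<L$ by (5). It follows that $y\mapsto\Phi(w,y,\cdot,\cdot)$ is an isomorphism from $V$ onto the image of $\Phi$.

### Diagonalization

As in the theory of flat moment matrices, define a product on $V$ by
$$\Phi(a,b,\cdot,\cdot)=\Phi(w,a\circ b,\cdot,\cdot).$$
It is commutative with unit $w$. It is associative because
$$\beta((a\circ b)\circ c,e)=\Phi(a\circ b,c,w,e)=\Phi(a,b,c,e)$$
is symmetric in $a,b,c$. All the $v_i$ have the same square in this algebra.

Write $V$ as a product of local algebras. In each factor the images of the $v_i$ span and have the same square, so they are units. We have $(v_i-v_1)\circ(v_i+v_1)=0$. The sum of these two factors is a unit, so one of them is a unit. Thus $v_i=\pm v_1$ in each local factor, and each local factor is one-dimensional.

So $V\cong\mathbb R^m$. The form $\Phi(a,b,c,e)=\beta(a\circ b\circ c\circ e,w)$ is then a combination of the fourth powers of the $m$ characters. The coefficients are nonzero because $\beta$ is nondegenerate. Rescaling the characters, we obtain a basis $y_1,\dots,y_m$ of $V$ such that, with $y_0=w$,
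$$\Psi=\sum_{j=0}^mc_jy_j^4,\qquad c_j\ne0,\qquad g(y_j,v_i)=\pm1.$$

Characters do not vanish at the unit, so $g(y_j,w)\ne0$ for $j\ge1$. Since $g(w,w)=0$, the vector $w$ is not a multiple of any of $y_1,\dots,y_m$. Hence $y_0^2,\dots,y_m^2$ are linearly independent. The symmetric forms that are constant on the pairs $(v_i,v_i)$ make up a space of dimension $\binom{m+1}2-(N-1)=m+1$, so the $y_j^2$ are a basis of it. In particular, we can write $g=\sum_jg_jy_j^2$.

### The numerical condition

Put $\Gamma_{jk}=g(y_j,y_k)$ and $s_j=\gamma-\Gamma_{jj}$, so that $s_0=\gamma$. The first identity in (23) gives $h=\sum_j(c_j+\gamma Lg_j/2)y_j^2$. Comparing coefficients in the second identity and in (24) gives
$$g_j=\frac{2c_js_j}{L\tau},\qquad \Gamma_{jk}^2=1+\frac{s_js_k}\tau-\frac L{c_j}\delta_{jk},\tag{25}$$
where $\delta_{jk}$ is the Kronecker symbol. In particular, $g_0=2\gamma/(d+4)$.

We have $y_k=\sum_jg_j\Gamma_{jk}y_j$, and the linear relations among $y_0,\dots,y_m$ form a one-dimensional space. Hence
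$$\delta_{jk}-g_j\Gamma_{jk}=a_jb_k$$
for some numbers $a_j,b_k$. The case $j=k=0$ shows that $b_0\ne0$. If $g_j=0$ for some $j\ge1$, then $a_jb_0=0$ and $a_jb_j=1$, which is impossible. So $\operatorname{diag}(1/g_j)-\Gamma$ is defined, symmetric and of rank one. Putting $\pi_j=|1/g_j-\Gamma_{jj}|$, we obtain
$$\pi_j\pi_k=\Gamma_{jk}^2=1+\frac{s_js_k}\tau\quad(j\ne k),\qquad \pi_0=\frac{d+4}{2\gamma}.$$

The matrix $\Theta_{jk}=1+s_js_k/\tau-\pi_j\pi_k$ is therefore diagonal. Its rank is at most $3$, so $\Theta_{ll}=0$ for some index $l$. Then $\pi_l\ge1$, and $\pi_j\pi_l=1+s_js_l/\tau$ for all $j$. Consequently
$$\pi_l^2\,\Theta_{jk}=(s_j-s_l)(s_k-s_l)/\tau\qquad\text{for all }j,k.$$
Thus at most one index has $s_j\ne s_l$, and $\Theta_{jj}=0$ exactly when $s_j=s_l$.

Suppose $\Theta_{00}\ne0$. Then $s_j=s_l$ and $\pi_j=\pi_l$ for all $j\ge1$. By (25) with $j=k$, the coefficients $c_j$ are equal for $j\ge1$, and hence so are the $g_j$. This gives the contradiction
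$$0=g(w,w)=\sum_{j=1}^mg_j\Gamma_{j0}^2=m\,g_1\pi_0\pi_l\ne0.$$

So $\Theta_{00}=0$, which says
$$\frac{(d+4)^2}{4\gamma^2}=1+\frac{\gamma^2}\tau=\frac{d+4}\tau.$$
Substituting $\tau=d+4-\gamma^2$ gives
$$(d+8)\gamma^2=(d+4)^2.$$
Lisoněk's parameters $d=8$, $\gamma=3$ satisfy this equation. In general, since $\gamma$ is an integer, it forces $d+8$ to divide $16$. This is impossible for $d\ge9$. ∎
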